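\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\dv}{div}

\title[Optimal dependence on dimension and volume]{Quantitative Faber-Krahn Inequalities with Optimal Dependence on the Dimension and the Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to an absolute factor, the best constant in the quantitative Faber-Krahn inequality on Euclidean space, the round sphere and hyperbolic space, in every dimension and for every volume. If $\lambda(v)$ is the first Dirichlet eigenvalue of a ball of volume $v$, then every bounded open set $\Om$ of volume $v$ admits a ball $B$ of that volume with
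\[
\lambda_1(\Om)-\lambda(v)\ge c\,\big(\lambda(v/2)-\lambda(v)\big)\Big(\frac{|\Om\Delta B|^2}{v^2}+\int|u_\Om-u_B|^2\Big),
\]
where $c>0$ is an absolute constant. Two equal balls show that only the value of $c$ can be improved. We also control the gradient of the eigenfunction, with the optimal power. The main tool is a new quantitative isoperimetric inequality with an absolute constant. In $\R^n$ it says that the relative perimeter deficit is at least $c/n$ times the squared asymmetry, which is the optimal order in $n$.
\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge2$ and let $M$ be $\R^n$, the round sphere $S^n$, or hyperbolic space $H^n$. For a bounded open set $\Om\subset M$ with $0<|\Om|<|M|$, let
\[
\lambda_1(\Om)=\min\Big\{\int|\na u|^2:\ u\in H^1_0(\Om),\ \int u^2=1\Big\},
\]
and let $u_\Om$ be any nonnegative minimizer, extended by zero. Write $\lambda(v)$ for the first eigenvalue of a geodesic ball of volume $v$. The Faber-Krahn inequality asserts that $\lambda_1(\Om)\ge\lambda(|\Om|)$.

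Allen, Kriventsov and Neumayer \cite[Theorem 1.1]{AKN} proved that, when $|\Om|=v$,
\begin{equation}\label{akn}
\lambda_1(\Om)-\lambda(v)\ge c(n,v)\inf_{|B|=v}\Big(|\Om\Delta B|^2+\int|u_\Om-u_B|^2\Big),
\end{equation}
the infimum being taken over balls. The powers are optimal, but the proof is by contradiction and gives no information on $c(n,v)$. Its behavior for extreme volumes is left open in \cite{AKN}. Our first theorem identifies this constant in terms of
\[
\kappa=\lambda(v/2)-\lambda(v),
\]
which is the deficit of a disjoint union of two equal balls.

\begin{theorem}[Faber-Krahn stability with the optimal constant]\label{t:main}
There is an absolute constant $c>0$ with the following property. For every $n\ge2$, every $M$ as above and every bounded open $\Om\subset M$ with $|\Om|=v\in(0,|M|)$, there is a ball $B$ of volume $v$ such that
\begin{equation}\label{main}
\lambda_1(\Om)-\lambda(v)\ge c\,\kappa\Big(\frac{|\Om\Delta B|^2}{v^2}+\int_M|u_\Om-u_B|^2\Big).
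\end{equation}
For each $n$, $M$ and $v$, the statement is false with any $c>8$.
\end{theorem}

\begin{remark}[Size of the constant]{\rm
On $\R^n$ we have $\kappa=(2^{2/n}-1)\lambda(v)$, so \eqref{main} takes the form
\[
\frac{\lambda_1(\Om)}{\lambda_1(B)}-1\ge\frac cn\Big(\frac{|\Om\Delta B|^2}{|\Om|^2}+\int|u_\Om-u_B|^2\Big).
\]
On $S^n$, $\kappa\to n$ as $v\to|S^n|$, so the constant does not degenerate. On $H^3$, where $\lambda_1(B_R)=1+\pi^2/R^2$, it decays like $(\log v)^{-3}$ as $v\to\infty$.}
\end{remark}

On $\R^n$, the bound for $|\Om\Delta B|^2$ in \eqref{akn} is due to Brasco, De Philippis and Velichkov \cite{BDV}. The eigenfunction bound rests on the free boundary regularity theory of \cite{AKNlin}. It was extended to resolvents and higher eigenfunctions in \cite{AKNres}, again with unspecified constants; we do not treat those extensions here. The closest earlier result is that of Guerra, Machado and Ramos \cite{GMR}, who proved the bound for $|\Om\Delta B|^2$ on $\R^n$ with a computable dimensional constant, solving a problem from \cite{BDP}. Their method was carried to the fractional Laplacian in \cite{GNR}. Theorem~\ref{t:main} goes past \cite{GMR} by finding the true order of the constant, by including the eigenfunction, and by covering the curved spaces.

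It is observed in \cite{AKN} that the $L^2$ norm in \eqref{akn} cannot be replaced by the $H^1$ norm, and it is asked whether the latter is controlled with some larger power. The answer is yes, and the quadratic power survives on $\Om\cap B$.

\begin{theorem}[Gradient stability]\label{t:grad}
If $M=S^n$, assume $v\le|S^n|/2$. The ball in Theorem~\ref{t:main} can be chosen so that, for an absolute $c>0$,
\[
\lambda_1(\Om)-\lambda(v)\ge c\,\kappa\bigg[\int_{\Om\cap B}\frac{|\na u_\Om-\na u_B|^2}{\lambda_1(\Om)}+\Big(\int_M\frac{|\na u_\Om-\na u_B|^2}{\lambda_1(\Om)}\Big)^2\bigg].
\]
\end{theorem}
The fourth power of the $H^1$ distance is optimal: an ellipsoidal perturbation of size $t$ has deficit $O(t^2)$, while $\int_{B\setminus\Om}|\na u_B|^2$ is at least of order $t$.

\medskip
Both theorems rely on a corresponding result for the perimeter $P$. Let $\sn t$ denote $t$, $\sin t$ or $\sinh t$ when $M$ is $\R^n$, $S^n$ or $H^n$, respectively.

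\begin{theorem}[Isoperimetric stability with an absolute constant]\label{t:iso}
There is an absolute $c>0$ such that, if $E\subset M$ has the volume of a ball of radius $s$, then for some ball $B$ of that radius
\[
P(E)-P(B)\ge c\,\frac{n-1}{\sn^2s}\,\frac{|E\Delta B|^2}{P(B)}.
\]
In particular, $P(E)/P(B)-1\ge\frac c{2n}|E\Delta B|^2/|E|^2$ on $\R^n$.
\end{theorem}
Two distant equal balls in $\R^n$ have relative deficit $2^{1/n}-1$, so the order $1/n$ is optimal. The Euclidean inequality with a dimensional constant is due to Fusco, Maggi and Pratelli \cite{FMP}. Figalli, Maggi and Pratelli \cite{FiMP} obtained an explicit constant, which is a much higher power of $1/n$. The curved cases, with unspecified constants, are in \cite{BDF,BDS}, and a dimension-free Gaussian inequality is in \cite{BBJ}.

\subsection{Proofs of the main theorems}
The plan for Theorem~\ref{t:iso} is modeled on the work of Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} on the Sobolev inequality. We prove a local estimate under a smallness assumption that does not involve $n$, cutting the perturbation into a near part and a far part. We then remove the smallness by a continuity argument, an idea that goes back to Christ \cite{Christ}. The near part is treated with spherical harmonics, as by Fuglede \cite{Fug}, using the excess of Fusco and Julin \cite{FJ}; see also the calibration argument of Hensel and Laux \cite{HL}. For the far part we stretch a thin shell inward and apply the sharp isoperimetric inequality at a smaller radius, where the mean curvature is larger.

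For Theorem~\ref{t:main} we use the idea of \cite{GMR}: differentiate the distance of the level sets from balls with respect to their radius. Unlike \cite{BDV,AKN,GMR}, we work directly with the eigenfunction, since the reduction to torsion through the Kohler-Jobin inequality loses a factor $n$. We apply Theorem~\ref{t:iso} at a single level, keep its center fixed, and propagate the information with a weighted Poincar\'e inequality whose constant is $\kappa$.

Section~\ref{s:iso} proves Theorem~\ref{t:iso}, and Section~\ref{s:fk} proves Theorems~\ref{t:main} and \ref{t:grad}. Throughout, $c$, $C$ and the constants in $\les,\ges,\asymp$ are absolute. We do not track their numerical values. An unmarked norm is that of $L^2(M)$.

\section{Quantitative stability for the isoperimetric inequality}\label{s:iso}

\subsection{A length scale}
We use polar coordinates $(r,\theta)$ about a center $o$, with $d\theta$ the uniform probability measure on $S^{n-1}$. Set $B_t=\{r<t\}$ and
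\[
m(t)=|B_t|,\quad S=m',\quad H=\frac{S'}S,\quad V=-H'=\frac{n-1}{\sn^2},\quad \ell=(H^2+V)^{-1/2}.
\]
The volume element is $S(r)\,dr\,d\theta$, and $\dv\na r=H(r)$. The isoperimetric inequality reads $P(E)\ge I(|E|)$, where $I(m(t))=S(t)$. Since $I'(m(t))=H(t)$, the function $I$ is concave. The next lemma shows that $\ell$ is the scale on which the geometry varies.

\begin{lemma}\label{l:scale}
\begin{enumerate}
\item[(a)] $|(\log\ell)'|\le\sqrt V\le1/\ell$, $|(\log S)'|\le1/\ell$ and $|(\log V)'|\le2/\ell$. Also $\ell(0^+)=0$, and $\ell$ increases where $H>0$.
\item[(b)] $m\ges S\ell$, and $m\asymp S\ell$ where $H\ge0$. On $S^n$, $|S^n|-m\asymp S\ell$ where $H\le0$.
\item[(c)] $\lambda_1(B_s)\les\ell(s)^{-2}$, and $\lambda_1(B_s)\asymp\ell(s)^{-2}$ if $m(s)\les S(s)\ell(s)$.
\end{enumerate}
\end{lemma}
In particular $\ell,S,V$ change by bounded factors on any interval with $\int dr/\ell\les1$, such as $|r-s|\le\ell(s)/2$. They change by factors $1+O(\e)$ on $|r-s|\le\e\ell(s)$. We use this without further comment.

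\begin{proof}
Part (a) follows from $V'=-2HV/(n-1)$ and $\ell'=\frac n{n-1}HV\ell^3$. It gives $m\ges S\ell$. If $H(s)\ge0$, then $V$ decreases on $(0,s)$, so $S(s-x)\le S(s)e^{-H(s)x-V(s)x^2/2}$. Integrating in $x$ gives $m\les S\ell$. The last claim in (b) follows by symmetry. For (c), use a test function supported in $\{s-\ell(s)/2<r<s\}$, and Cheeger's inequality $\lambda_1(B_s)\ge S(s)^2/4m(s)^2$.
\end{proof}

\subsection{Splitting the deficit}\label{ss:split}
Let $E$ have finite perimeter, outer normal $\nu$ and volume $m(s)$. Write $\nu_r=\nu\cdot\na r$ and $D=P(E)-S(s)$. For the rest of this section, $S,H,V,\ell$ without an argument are evaluated at $s$. For $t\ne s$ put
\[
A_t=\begin{cases}E\setminus B_t,&t>s,\\ B_t\setminus E,&t<s,\end{cases}
\qquad
p(t)=\begin{cases}P(E;\{r>t\}),&t>s,\\ P(E;\{r<t\}),&t<s,\end{cases}
\]
and let $a(t)$ be the area of the trace of $A_t$ on $\pa B_t$. Then $P(A_t)=p(t)+a(t)$ and $P(B_t\Delta A_t)=S(t)+p(t)-a(t)$. Define
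\[
d(t)=p(t)-a(t)\mp H|A_t|,
\]
with the upper sign for $t>s$. Given $0<\tau\le\e_0\ell$, where $\e_0$ is a small absolute constant, we measure the distance from $E$ to $B_s$ by
\begin{equation}\label{defg}
g=\frac1S\int_{E\Delta B_s}\min(|r-s|,\tau)=\frac1S\int_{s-\tau}^{s+\tau}|A_t|\,dt,\qquad \Gamma=VSg.
\end{equation}
Finally, let $\mathcal Z=\{|r-s|\le\tau\}$ and $X=\int_{\pa^*E\cap\mathcal Z}(1-\nu_r)$. Note that $|\nu-\nu_r\na r|^2\le2(1-\nu_r)$.

\begin{lemma}\label{l:split}
For $0<|t-s|\le\tau$ the following hold.
\begin{enumerate}
\item[(a)] $|t-s||A_t|\le Sg$, \ $g\les\tau\ell$, \ and \ $|E\Delta B_s|\les S(\sqrt g+g/\tau)$.
\item[(b)] $D=d(s+\tau)+d(s-\tau)+X-\int_{(E\Delta B_s)\cap\mathcal Z}|H(r)-H|$.
\item[(c)] If $g\le\tau^2$, then $d(t)\ge-CV(|t-s|+|A_t|/S)|A_t|$ and $X+|d(t)|\les D+\Gamma$.
\item[(d)] $\int_{\pa^*E}(1-\nu_r)\les D+Sg/\tau^2$.
\end{enumerate}
\end{lemma}
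\begin{proof}
(a) The first bound holds because $|A_t|$ decreases as $t$ moves away from $s$, and the second follows from Lemma~\ref{l:scale}(b). For the third, use $|E\Delta B_s|\le|A_{s+x}|+|A_{s-x}|+CSx$ with $x=\min(\sqrt g,\tau)$.

(b) Let $t_-<s<t_+$ and $\mathcal Z'=\{t_-\le r\le t_+\}$. The divergence theorem for $\na r$ on $E\cap\mathcal Z'$ and on $B_s\cap\mathcal Z'$ gives
\[
\int_{\pa^*E\cap\mathcal Z'}\nu_r=S-a(t_+)-a(t_-)+\int_{\mathcal Z'}(\one_E-\one_{B_s})H(r).
\]
Since $\int_{\mathcal Z'}(\one_E-\one_{B_s})=|A_{t_-}|-|A_{t_+}|$ and $H(\cdot)$ is decreasing, this yields (b), and its analogue for $\mathcal Z'$.

(c) Let $m(t')=|B_t\Delta A_t|$. By (a), $|A_t|\les S\sqrt g\le S\tau$, so $|t'-t|\les|A_t|/S$ if $\e_0$ is small. The isoperimetric inequality for $B_t\Delta A_t$ and the concavity of $I$ give $d(t)\ge-|H(t')-H||A_t|$. This is the first claim, and by (a) it implies $d(t)\ge-C\Gamma$. The integral in (b) is at most $C\Gamma$, so the second claim follows from (b) and its analogues for $\mathcal Z'\subset\mathcal Z$.

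(d) If $g>\tau^2$, bound the left side by $2P(E)$. Otherwise, by (a) there are $t_\pm$ with $\tau/2<\pm(t_\pm-s)<\tau$ and $a(t_\pm)\les Sg/\tau^2$. By (c), $X+2p(t_+)+2p(t_-)\les D+Sg/\tau^2$.
\end{proof}

\subsection{Stability for sets close to a ball}
Let $T(x)=\max(-\tau,\min(x,\tau))$, so that $Sg=\int(\one_E-\one_{B_s})T(r-s)$. As a function of the center $o$, the quantity $g$ attains its minimum, which we denote by $\mathfrak g(E)$. At a minimizing center, differentiating $\int_ET(r-s)$ with respect to $o$ gives
\begin{equation}\label{center}
\int_{E\cap\mathcal Z}\theta=0.
\end{equation}

\begin{proposition}\label{p:local}
There are absolute constants $\e,\eta>0$ such that, with $\tau=\e\ell$, if $\mathfrak g(E)\le\eta\tau^2$ then $D\ges VS\,\mathfrak g(E)$.
\end{proposition}
\begin{proof}
Take a minimizing center. On the sphere we may replace $E$ by its complement and $o$ by its antipode, so we assume $H\ge0$. We may also assume $D\le\Gamma$. Then Lemma~\ref{l:split}(c) gives
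\begin{equation}\label{Xd}
X+|d(t)|\les\Gamma\qquad(0<|t-s|\le\tau).
\end{equation}
We will choose $\e$, then a large number $N$, then $\eta$. Constants without subscripts do not depend on them. Put $\mathcal F=|A_{s+\tau}|+|A_{s-\tau}|$.

\emph{Step 1: the near part.} We claim that, for small $\e$,
\begin{equation}\label{step1}
\Gamma\le C_0(D+V\tau\mathcal F)
\end{equation}
with $C_0$ absolute. Define
\[
\xi(\theta)=\frac1S\int_{s-\tau}^{s+\tau}(\one_E-\one_{B_s})S(r)\,dr,\qquad\bar\xi=\int\xi\,d\theta,\qquad\xi_0=\xi-\bar\xi.
\]
Then $|\xi|\les\tau$ and $|\bar\xi|\le\mathcal F/S\le g/\tau\le\tau$. Let $j(\theta)$ count the points of $\mathcal Z$ where the outward ray in direction $\theta$ enters $E$. There $\nu_r<0$, so the area formula gives $S\int j\,d\theta\les X$. On a ray with $j=0$, the set $E\cap\mathcal Z$ is an initial segment of $\mathcal Z$. Therefore
\begin{equation}\label{Pi}
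\Pi:=V\int_{(E\Delta B_s)\cap\mathcal Z}|r-s|\le(\tfrac12+C\e)VS\int\xi_0^2\,d\theta+C\e^2X+CV\tau\mathcal F.
\end{equation}

Solve $-\Delta\zeta=\xi_0$ on $S^{n-1}$. By \eqref{center}, $\xi_0$ is orthogonal to the spherical harmonics of degree at most one, so $\int|\na\zeta|^2\le\frac1{2n}\int\xi_0^2$. Moreover $\|\na\zeta\|_\infty\les\tau/\sqrt n$. This is clear for $n=2$. For $n\ge3$ it follows by integrating in time the heat semigroup estimate $|\na P_t\xi_0|^2\le\frac{n-2}{e^{2(n-2)t}-1}\|\xi_0\|_\infty^2$; see \cite[Section 4.7]{BGL}.

The vector field $Y=\sn^2(r)\na(\zeta\circ\theta)$ is orthogonal to $\na r$, has length $\sn(r)|\na\zeta|$, and has divergence $-\xi_0$. The divergence theorem on $E\cap\mathcal Z$ gives
\[
\Big(S\int\xi_0^2\,d\theta\Big)^2=\Big(\int_{\pa^*E\cap\mathcal Z}Y\cdot\nu\Big)^2\le2X\,(1+C\e)\frac{n-1}V\int_{\pa^*E\cap\mathcal Z}|\na\zeta|^2.
\]
Each ray leaves $E$ at most $1+j(\theta)$ times in $\mathcal Z$. Writing $1=\nu_r+(1-\nu_r)$, we find
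\[
\int_{\pa^*E\cap\mathcal Z}|\na\zeta|^2\le(1+C\e)\frac S{2n}\int\xi_0^2\,d\theta+C\frac{\tau^2}nX.
\]
Thus $y=VS\int\xi_0^2$ satisfies $y^2\le(1+C\e)Xy+C\e^2X^2$, so $y\le(1+C\e)X$. By \eqref{Pi}, $\Pi\le(\frac12+C\e)X+CV\tau\mathcal F$. Lemma~\ref{l:split}(b),(c) now give
\[
D\ge X-(1+C\e)\Pi-CV\tau\mathcal F\ge X/3-CV\tau\mathcal F.
\]
Since $\Gamma=\Pi+V\tau\mathcal F$, this proves \eqref{step1}.

\emph{Step 2: the inner far part.} We claim that
\begin{equation}\label{step2}
V\tau|A_{s-\tau}|\les\big(\e+\e^{-1}|\log\eta|^{-1/2}\big)\Gamma.
\end{equation}
Let $a_0$ be the essential infimum of $a$ on $U=(s-\tau,s-\tau/2)$. For $t\in U$, the concavity of $I$ and $H\ge0$ give
\[
|A_t|/\ell\les|A_t|S/m(s)\le P(A_t)\le d(t)+2a(t).
\]
Hence $V\tau|A_{s-\tau}|\les V\tau\ell(\Gamma+a_0)\le\e\Gamma+\e^{-1}V\tau^2a_0$.

We have $\int_{s-\tau}^{s-\tau/4}a\le4Sg/\tau$. So $a(t)\le16Sg/\tau^2\le16\eta S$ on at least half of $U$, and also at some $\hat t\in(s-\tau/2,s-\tau/4)$. By \eqref{Xd}, $p(\hat t)\les Sg/\tau^2$. A subset of $S^{n-1}$ of normalized measure $\alpha\le1/2$ has normalized perimeter $\ges\alpha\sqrt{n\log(1/\alpha)}$. This is trivial for $n=2$, and is the Gaussian isoperimetric comparison \cite[Section 8.5]{BGL} for $n\ge3$. Apply it to the slices $\pa B_t\setminus E$ for $t$ in the good half of $U$. The coarea formula gives
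\[
\sqrt{V|\log\eta|}\;\tau a_0\les\int_{\pa^*E\cap\{r\in U\}}|\nu-\nu_r\na r|\le\big(2Xp(\hat t)\big)^{1/2}\les\sqrt V\,Sg/\tau.
\]
Thus $V\tau^2a_0\les|\log\eta|^{-1/2}\Gamma$, which proves \eqref{step2}.

\emph{Step 3: the outer far part.} We claim that, if $\eta$ is small in terms of $\e$ and $N$,
\begin{equation}\label{step3}
V\tau|A_{s+\tau}|\le\big(C\e^{-1}N^{-1/6}+C_{\e,N}\eta\big)\Gamma.
\end{equation}
Define $t_0<t_1<s$ by $H(t_0)-H=NV\ell$ and $H(t_1)-H=\sqrt NV\ell$. Since $V(\cdot)$ decreases on $(0,s)$, we have $s-t_0\le N\ell$. Also $H(t_0)\le(N+1)/\ell$. Hence $S(t_0)\ge e^{-N(N+1)}S$, and
\begin{equation}\label{VS}
V(r)/S(r)\le C_NV/S\qquad\text{for }t_0\le r\le s+\ell/2.
\end{equation}
Let $\varrho=m(t_1)/m(s)$. By Lemma~\ref{l:scale}, $S(t_1)\ges\varrho S$. It follows that $s-t_1\le m(s)/S(t_1)\les\ell/\varrho$ and $V(t_1)\les\varrho^{-2}V$. Therefore $\sqrt NV\ell=\int_{t_1}^sV(r)\,dr\les\varrho^{-3}V\ell$, that is, $\varrho\les N^{-1/6}$. Put $w(r)=\sqrt{S(r)V(r)}$. The Cauchy-Schwarz inequality on $(t_0,t_1)$ and on $(t_1,s+\tau)$ gives
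\begin{equation}\label{w}
\Big(\int_{t_0}^{s+\tau}w\Big)^2\les(\varrho N+\sqrt N)SV\ell^2\les N^{5/6}SV\ell^2.
\end{equation}

Let $\Phi:[s+\tau/2,s+\tau]\to[t_0,s+\tau]$ be the increasing bijection for which $w(\Phi)\Phi'$ is constant. Extend it by the identity for $r>s+\tau$. Let $\tilde A$ be the image of $A_{s+\tau/2}$ under $(r,\theta)\mapsto(\Phi(r),\theta)$. In the shell, this map stretches radially by $\Phi'$ and tangentially by $\sigma=\sn\Phi/\sn r$. We have $\sigma^{n-1}=S(\Phi)/S(r)\les1$, and by \eqref{w},
\[
\sigma^{n-3}\Phi'^2=\frac{w(\Phi)^2\Phi'^2}{w(r)^2}\les\e^{-2}N^{5/6}.
\]
With $\mu=\Phi'/\sigma$, the area formula transforms the density $1-\nu_r$ into
\[
\sigma^{n-1}\Big(\sqrt{\nu_r^2+\mu^2(1-\nu_r^2)}-\nu_r\Big)\le\sigma^{n-1}\max(1,\mu^2)(1-\nu_r).
\]
So the integral $\tilde X$ of $1-\nu_r$ over $\pa^*\tilde A\cap\{t_0<r\le s+\tau\}$ is $\les\e^{-2}N^{5/6}X$. The Jacobian $\sigma^{n-1}\Phi'$ is at most $C_{\e,N}$, so $|\tilde A|\le C_{\e,N}Sg/\tau$.

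The divergence theorem for $\na r$ on $\tilde A\cap B_{s+\tau}$ gives
\begin{align*}
P(B_{t_0}\cup\tilde A)-S(t_0)&=\tilde X+\int_{\tilde A\cap B_{s+\tau}}H(r)+d(s+\tau)+H|A_{s+\tau}|\\
&\le\tilde X+d(s+\tau)+H(t_0)|\tilde A|-NV\ell|A_{s+\tau}|.
\end{align*}
By the isoperimetric inequality, the left side is at least $H(t')|\tilde A|$, where $m(t')=m(t_0)+|\tilde A|$. For small $\eta$ we have $t'\le s+\ell/2$, and \eqref{VS} gives $H(t_0)-H(t')\le C_NV|\tilde A|/S$. Therefore
\[
NV\ell|A_{s+\tau}|\le C\e^{-2}N^{5/6}\Gamma+C_{\e,N}VSg^2/\tau^2.
\]
This implies \eqref{step3}, because $g\le\eta\tau^2$.

By \eqref{step2} and \eqref{step3}, we can choose $\e$, $N$ and $\eta$, in this order, so that $C_0V\tau\mathcal F\le\Gamma/2$. Then \eqref{step1} gives $\Gamma\le2C_0D$.
\end{proof}

\subsection{Removing the smallness assumption}
On the sphere we need the theorem of Barbosa, do Carmo and Eschenburg \cite{BCE} for boundaries that may be singular. We include the short argument.

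\begin{lemma}\label{l:locmin}
If $E\subset S^n$, with $0<|E|<|S^n|$, minimizes perimeter among sets of the same volume in an $L^1$ neighborhood of $E$, then $E$ is a ball.
\end{lemma}
\begin{proof}
Outside a closed set of dimension at most $n-8$, the boundary of $E$ is a smooth hypersurface $\Sigma$ of constant mean curvature $\mathsf h$ \cite{GMT,Morgan}. There are cutoffs vanishing near the singular set and tending to $1$ in $H^1(\Sigma)$ \cite{SZ,MR}. With them we may integrate by parts on $\Sigma$, and we may use the stability inequality
\[
\int_\Sigma(|\mathrm{II}|^2+n-1)\varphi^2\le\int_\Sigma|\na\varphi|^2
\]
for all Lipschitz $\varphi$ of mean zero. Let $x\in\R^{n+1}$ be the position vector and $\bar x$ its mean over $\Sigma$. Then $-\Delta_\Sigma x=\mathsf h\nu+(n-1)x$, so $|\Delta_\Sigma x|^2\le(n-1)(|\mathrm{II}|^2+n-1)$. Using the components of $x-\bar x$ as test functions,
\[
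(n-1)P(E)=-\int_\Sigma\Delta_\Sigma x\cdot(x-\bar x)\le\Big((n-1)P(E)\int_\Sigma(|\mathrm{II}|^2+n-1)|x-\bar x|^2\Big)^{1/2}\le(n-1)P(E).
\]
So equality holds throughout: $\Sigma$ is umbilic, $|x-\bar x|$ is constant, and $\Delta_\Sigma x$ is parallel to $x-\bar x$. If $\bar x\ne0$, then $\Sigma$ lies in a single geodesic sphere. If $\bar x=0$, then $\mathsf h=0$ and $\overline\Sigma$ is a union of great spheres. There is only one, since two would meet in a singular set of dimension $n-2$.
\end{proof}

We now prove a slightly stronger form of Theorem~\ref{t:iso}. It implies that theorem by Lemma~\ref{l:split}(a), applied with $\tau=\e_0\ell$.

\begin{theorem}\label{t:iso2}
If $|E|=m(s)$, there is a center for which
\[
P(E)-S\ges V\int_{E\Delta B_s}\min(|r-s|,\ell).
\]
\end{theorem}
\begin{proof}
Fix $\tau=\e\ell$ and $\eta$ from Proposition~\ref{p:local}. It suffices to prove $D\ges VS\mathfrak g(E)$. The proposition gives $D\ge D_0:=c\eta VS\tau^2$ for all sets with $\mathfrak g=\eta\tau^2$. Since always $\mathfrak g\les\tau^2$, it remains to show that $D\ge D_0$ when $\mathfrak g(E)>\eta\tau^2$. Note that $\mathfrak g$ is continuous in $L^1$ among sets of volume $m(s)$.

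On $S^n$, minimize the perimeter over the closed class $\{\mathfrak g\ge\eta\tau^2\}$. If the minimum were less than $S+D_0$, a minimizer would have $\mathfrak g>\eta\tau^2$. It would then be a local minimizer which is not a ball, contrary to Lemma~\ref{l:locmin}.

On $\R^n$ and $H^n$, we may assume by approximation that $E$ is bounded. For a half-space $\mathcal H$ with reflection $\sigma$, the polarization
\[
E^{\mathcal H}=\big((E\cup\sigma E)\cap\mathcal H\big)\cup(E\cap\sigma E)
\]
has the same volume as $E$ and no larger perimeter \cite{Baern}. It depends continuously on $\mathcal H$ in $L^1$, and equals $E$ when $E\subset\mathcal H$. So every finite iterate of polarizations is joined to $E$ by a continuous path of sets of volume $m(s)$ and perimeter at most $P(E)$.

These iterates come arbitrarily close to a ball. Indeed, the iterates with $o\in\mathcal H$ form a precompact family in $L^1$. A minimizer of $F\mapsto\int_Fr$ in its closure is fixed by all such polarizations, so it is $B_s$. Hence some path contains a set with $\mathfrak g=\eta\tau^2$, and $D\ge D_0$.
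\end{proof}

\section{Quantitative stability for the Faber-Krahn inequality}\label{s:fk}

Let $m(R)=v$, $B=B_R$, $u=u_\Om$, $\lambda=\lambda(v)$, $\lambda_\Om=\lambda_1(\Om)$ and $\delta=\lambda_\Om-\lambda$. The center will be chosen in Proposition~\ref{p:prop}. The distances in Theorems~\ref{t:main} and \ref{t:grad} are bounded by absolute constants. So we may assume
\begin{equation}\label{small}
\delta\le c_0\kappa
\end{equation}
for a small absolute $c_0\le1/2$.

Let $u^*=u^*(r)$ be the symmetric decreasing rearrangement of $u$. A second eigenfunction of $B$ has a nodal domain of volume at most $v/2$, so $\lambda_2(B)\ge\lambda+\kappa$. Since $\|\na u^*\|^2\le\lambda+\delta$, expanding in eigenfunctions gives
\begin{equation}\label{radial}
\|u^*-u_B\|^2\le2\delta/\kappa,\qquad\|\na(u^*-u_B)\|^2\le\delta+2\lambda\delta/\kappa.
\end{equation}
Our task is therefore to compare $\Om$ with $B$ and $u$ with $u^*$. We distinguish two cases, by means of a large absolute constant $L\ge1$.

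\emph{Case II} is the case $M=S^n$ and $\int_{\pi/2}^R\sqrt V>L$. Use the test function equal to $1$ on $B_{\pi/2}$ and to $(1-L^{-1}\int_{\pi/2}^r\sqrt V)_+$ outside. Since $\sqrt VS\les n|S^n|$, it shows that $\lambda\les n/L$. Also $\kappa\le\lambda(|S^n|/4)\les n$. We fix $L$ and take $c_0$ so that $\lambda,\delta\le n/100$. If $\bar u$ is the mean of $u$ on $S^n$, the Poincar\'e inequality gives
\begin{equation}\label{var}
\|u-\bar u\|^2\le\lambda_\Om/n\le1/50,\qquad\bar u^2|S^n|\ge49/50.
\end{equation}
Moreover $\|u-u^*\|\le2\|u-\bar u\|$ and $|\Om\Delta B|\le2|S^n\setminus\Om|\le2\|u-\bar u\|^2/\bar u^2$. If $\delta>\lambda$, these bounds and \eqref{radial} already prove \eqref{main}, for any center.

\emph{Case I} is every other case. If $M=S^n$ and $R>\pi/2$, then $\ell\asymp n^{-1/2}$ on $[\pi/2,R]$ and $R-\pi/2\les n^{-1/2}$. So in Case I, Lemma~\ref{l:scale} gives
\begin{equation}\label{caseI}
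m(s)\asymp S(s)\ell(s),\quad\lambda_1(B_s)\asymp\ell(s)^{-2}\quad(0<s\le R),\qquad\kappa\le\lambda(v/2)\les\lambda.
\end{equation}
Thus, in both cases, we may assume from now on that $\delta\le\lambda$.

\subsection{The level sets}
Let $m(R_1)=|\{u>0\}|$, and put $E_s=\{u>u^*(s)\}$ for $s\le R_1$. If $R_1<R$, extend this to a nested family with $|E_s|=m(s)$ and $E_R=\Om$. Write $E_s=\{\rho<s\}$, with $\rho=R$ outside $\Om$. Then $u=u^*(\rho)$, and $\rho$ is equimeasurable with $\min(r,R)$.

Since $\Delta u\neq0$ in $\{u>0\}$, the critical set of $u$ there is null. So the coarea formula shows that $(u^*)'\ne0$ a.e.\ in $(0,R_1)$. With $\gamma=|\na u|/|(u^*)'(s)|$ on $\pa^*E_s$, it also gives
\begin{equation}\label{coarea}
\int_{E_s}\varphi=\int_0^s\int_{\pa^*E_t}\frac\varphi\gamma\,dt\quad(s\le R_1),\qquad\text{in particular}\quad\int_{\pa^*E_s}\frac1\gamma=S(s)\ \text{ a.e.}
\end{equation}
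Define $F,b,W,q$ on $(0,R]$ by
\[
F(s)=\lambda_\Om\int_0^su^*S,\qquad b=\frac FS,\qquad W=b^2S,\qquad-(u^*)'=(1-q)b.
\]
Testing the equation for $u$ with $(u-t)_+$ gives $\int_{\pa^*E_s}|\na u|=F(s)$ a.e., that is, $\int_{\pa^*E_s}\gamma=S/(1-q)$. Hence, with $D(s)=P(E_s)-S(s)$,
\begin{equation}\label{q}
\frac{qS}{1-q}=\int_{\pa^*E_s}\frac{(\gamma-1)^2}\gamma+2D(s)\qquad\text{for a.e. }s<R_1.
\end{equation}
So $0\le q\le1$, with $q=1$ on $(R_1,R)$. The following lemma collects what we need about the weight $W$.

\begin{lemma}\label{l:W}
\begin{enumerate}
\item[(a)] $\lambda_\Om u^*\les b/\ell$ and $|(\log b)'|+|(\log W)'|\les1/\ell$.
\item[(b)] $\int_0^RWq\le2\delta$ and $\int_0^RW\asymp\lambda$.
\item[(c)] $\int_0^RW\varphi'^2\ge\frac\kappa2\int_0^RW\varphi^2$ for all Lipschitz $\varphi$ with $\varphi(R)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Since $u^*$ decreases, $0\le F'/F=\lambda_\Om u^*/b\le S/m\les1/\ell$.

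(b) Integrating by parts, $\int W(1-q)=-\int F(u^*)'=\lambda_\Om$. The radial function $U=\int_r^Rb\in H^1_0(B)$ solves $-\Delta U=\lambda_\Om u^*$, so $\int W=\|\na U\|^2\le\lambda_\Om^2/\lambda$. Subtracting, $\int Wq\le\lambda_\Om\delta/\lambda\le2\delta$.

(c) Let $\psi=b\varphi$. Integration by parts and $F'/S=\lambda_\Om u^*$ give
\[
\int_0^R(\psi'^2+V\psi^2)S=\int_0^R\frac{((F\varphi)')^2}S=\int_0^RW\varphi'^2+\lambda_\Om\int_0^RW(1-q)\varphi^2.
\]
Apply the Faber-Krahn inequality to $\psi(r)\theta_1$ on the half ball $B\cap\{\theta_1>0\}$. It shows that the left side is at least $\lambda(v/2)\int W\varphi^2$. Finally, $\lambda(v/2)-\lambda_\Om\ge\kappa/2$ by \eqref{small}.
\end{proof}

Fix a center and a number $\tau$. Let $g(s)$ be the quantity \eqref{defg} for $E=E_s$, and let $\tilde g=\min(g,\tau^2)$.

\begin{lemma}\label{l:ode}
On any compact interval in $(0,R]$ where $\tau\le\e_0\ell$, the function $g$ is Lipschitz, and
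\[
|\tilde g'|\les\sqrt{\tilde g\,q}+\tau q+\tau V\tilde g\qquad\text{a.e.}
\]
\end{lemma}
\begin{proof}
Recall that $Sg=\int(\one_{E_s}-\one_{B_s})T(r-s)$. As the sets $E_s$ are nested, $|(Sg)'|\les\tau S$, and so $|g'|\les\tau$. It therefore suffices to consider points where $g<\tau^2$ and $q\le1/2$. By \eqref{coarea},
\[
(Sg)'=\int_{\pa^*E_s}\frac{T(r-s)}\gamma-\int_{\mathcal Z}(\one_{E_s}-\one_{B_s}).
\]
In the notation of Section~\ref{ss:split}, $\int_{\pa^*E_s}T(r-s)=\int_0^\tau(p(s+x)-p(s-x))\,dx$. Substitute $p=d+a\pm H|A_t|$. The terms with $a$ cancel the integral over $\mathcal Z$, and the terms with $H$ add up to $HSg=S'g$. We are left with
\[
Sg'=\int_{\pa^*E_s}T(r-s)\Big(\frac1\gamma-1\Big)+\int_0^\tau\big(d(s+x)-d(s-x)\big)\,dx.
\]
By \eqref{q}, $D(s)\le qS$. So Lemma~\ref{l:split}(c) bounds the second integral by $C\tau S(q+Vg)$. It also gives
\[
\int_{\pa^*E_s}T(r-s)^2=2\int_{s-\tau}^{s+\tau}|t-s|\,p(t)\,dt\les S(g+\tau^2q).
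\]
Since $1/\gamma\le2+4(\gamma-1)^2/\gamma$, the same bound holds for $\int T(r-s)^2/\gamma$. By the Cauchy-Schwarz inequality and \eqref{q}, the first integral is $\les S\sqrt{(g+\tau^2q)q}$ in absolute value.
\end{proof}

\subsection{Propagation between levels}
Since $\int_0 W^{-1}$ diverges at the origin, there is a unique $s_0\in(0,R)$ such that
\[
\K:=\int_{s_0}^RWV=\Big(\int_{s_0}^R\frac1W\Big)^{-1}.
\]
By the Cauchy-Schwarz inequality, $\int_{s_0}^R\sqrt V\le1$. So $\ell\asymp\ell(R)$ on $[s_0,R]$, and $s_0\ge\pi/2$ in Case II. If $R-s_0\le\ell(R)/2$, then Lemma~\ref{l:W}(a) and the definition of $s_0$ give $V(R)(R-s_0)^2\asymp1$. Hence in all cases $R-s_0\ges\ell(R)$. Using Lemma~\ref{l:W}(a) again,
\begin{equation}\label{WK}
W\ges\K\ell\quad\text{on }[s_0,R].
\end{equation}

We now fix a radius $s_1$, an interval $J$, and $\tau$.

In Case I, choose $s_1<R$ with $H(s_1)>0$ and $\ell(s_1)=c_1\ell(R)$, where $c_1$ is a small absolute constant. Let $J=[\min(s_0,s_1-\ell(s_1)/2),R]$ and $\tau=\e_0\min_J\ell$. By \eqref{caseI}, $(\log m)'\asymp1/\ell$ on $(0,R]$. So multiplying the volume of $B_{s_1}$ by a bounded factor changes $\ell$ by a bounded factor, and we can fix $c_1$ so that
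\begin{equation}\label{coerc}
\lambda\big(2m(s_1+\tau)\big)\ge4\lambda.
\end{equation}

In Case II, let $J=[s_0,R]$, $\tau=\min(\e_0\min_J\ell,(R-s_0)/2)$ and $s_1=s_0+\tau$.

In both cases $J$ contains $[s_0,R]$ and $[s_1-\tau,s_1+\tau]$, and $\ell\asymp\tau$ on $J$. From now on $\ell$ without an argument means $\ell(R)$. By Lemma~\ref{l:split}(a), $g\asymp\tilde g$ on $J$. In Case I, $\lambda\asymp\ell^{-2}$.

\begin{lemma}\label{l:K}
In Case I, $\kappa\int_0^tW\les W(t)/\ell$ for $t\in J$, and $\K\ges\kappa\lambda$. In Case II, $W(s_0)\les\K\ell$ and $\K\ges nS(R)^2/|S^n|^2$.
\end{lemma}
\begin{proof}
\emph{Case I.} For $t\le R-\tau$, the first claim is Lemma~\ref{l:W}(c) with $\varphi(s)=\min(1,(t+\tau-s)_+/\tau)$. It extends to $t\le R$ because $\kappa\les\ell^{-2}$. Taking $t=R$ gives $\kappa\lambda\les W(R)/\ell$.

Let $\beta=u^*/b$, so that $\beta(R)=0$ and $0\le\beta\les\ell$ on $J$. Let $\Xi=W(1-H\beta+\lambda_\Om\beta^2)$. Since $W'/W=2\lambda_\Om\beta-H$, a computation gives
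\[
\beta'=q-\Xi/W,\qquad\Xi'=WV\beta+qW'.
\]
As $\Xi(R)=W(R)$, it follows that $\Xi\ge W(R)-C\K\ell-C\delta/\ell$ on $[s_0,R]$. By \eqref{WK}, $\int_{s_0}^Rq\les\delta/(\K\ell)$. Therefore
\[
\ell\ges\beta(s_0)=\int_{s_0}^R\Big(\frac\Xi W-q\Big)\ge\frac{W(R)-C\K\ell-C\delta/\ell}\K.
\]
Thus $\kappa\lambda\les W(R)/\ell\les\K+\delta\lambda$. The last term is absorbed if $c_0$ is small.

\emph{Case II.} Since $F$ increases and $s_0\ge\pi/2$, we have $1/\K\le F(s_0)^{-2}(|S^n|-m(s_0))\les\ell/W(s_0)$.

Next let $x=R-\pi/2$. The function $\log(1/S)$ is convex, and it increases by at least $(n-1)x^2/2$ on $[\pi/2,R]$. Also $\sin R/\ell\le(n-1)x+\sqrt{n-1}$. So
\[
\int_{\pi/2}^R\frac1S\le\frac1{S(R)}\min\Big(x,\frac2{(n-1)x}\Big)\les\frac\ell{S(R)\sin R}.
\]
By \eqref{var}, $|S^n|^{-1/2}\les u^*(\pi/2)\le F(R)\int_{\pi/2}^RS^{-1}$. Hence
\[
\K\ges W(R)V(R)\ell\ges\frac{nS(R)}{\ell\,|S^n|}\ges\frac{nS(R)^2}{|S^n|^2},
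\]
where the last step uses $S(R)\ell\les|S^n|$.
\end{proof}

The next proposition chooses the center and contains the estimate for $\Om\Delta B$.

\begin{proposition}\label{p:prop}
There is a center for which
\[
\max_{[s_0,R]}g\les\frac\delta\K,\qquad\int_JWg\les\frac\delta\kappa,\qquad\frac{|\Om\Delta B|^2}{v^2}\les\frac\delta\kappa.
\]
\end{proposition}
\begin{proof}
By Lemma~\ref{l:W}(b), there is $s_*\in(s_0,R)$, outside any given null set, with $q(s_*)\le2V(s_*)\delta/\K$. If $q(s_*)\le1/2$, then $D(s_*)\le q(s_*)S(s_*)$, and we take the center given by Theorem~\ref{t:iso2} for $E_{s_*}$. If $q(s_*)>1/2$, we take any center and use $\tilde g\le\tau^2\le1/V(s_*)$. In either event $\tilde g(s_*)\les\delta/\K$.

We have $\int_J\tau V=\tau(H(\min J)-H(R))\les1$. Let $s,s'\in J$, and let $G$ be the maximum of $\tilde g$ between them. Lemma~\ref{l:ode} and Gr\"onwall's lemma give $G\les\tilde g(s')+\sqrt G\,|\int_s^{s'}\sqrt q|+\tau|\int_s^{s'}q|$. Hence
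\begin{equation}\label{gron}
\tilde g(s)\les\tilde g(s')+\Big(\int_s^{s'}\sqrt q\Big)^2+\tau\Big|\int_s^{s'}q\Big|.
\end{equation}
Now $(\int_{s_0}^R\sqrt q)^2\le\K^{-1}\int Wq$, and $\tau\int_{s_0}^Rq\les\K^{-1}\int Wq$ by \eqref{WK}. Taking $s'=s_*$ proves the first bound.

In Case II, $V\ge n-1\ges\kappa$, so $\int_JW\les\K/\kappa$ and the second bound follows. In Case I, take $s'=R$ in \eqref{gron} and integrate against $W$ over $J$. The first term contributes $\les\lambda\delta/\K\les\delta/\kappa$. The second contributes $\les\delta/\kappa$ by Lemma~\ref{l:W}(c) with $\varphi=\int_s^R\one_J\sqrt q$. The third contributes at most $\tau\int_Jq(t)\int_0^tW\,dt\les\delta/\kappa$, by Lemma~\ref{l:K}.

Finally, $|\Om\Delta B|^2\les S(R)^2\delta/\K$ by Lemma~\ref{l:split}(a). In Case I, $S(R)^2\asymp v^2\lambda$. In Case II, $v\ge|S^n|/2$ and $\kappa\les n$. So Lemma~\ref{l:K} gives the third bound.
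\end{proof}

\subsection{The eigenfunction}
Fix a smooth cutoff $\chi$ with $0\le\chi\le1$, equal to $1$ on $[0,s_1]$ and to $0$ beyond $s_1+\tau$, with $|\chi'|\les\tau^{-1}$ and $|\chi''|\les\tau^{-2}$. Split $u^*=f+h$, where
\[
f(s)=\int_s^R\chi\,|(u^*)'|,\qquad h(s)=\int_s^R(1-\chi)|(u^*)'|,
\]
both extended by zero for $s>R$. We estimate the two parts of $u-u^*$ separately, beginning with the upper one.

\begin{proposition}\label{p:top}
The function $Z=f(\rho)-f(r)$ satisfies $\|Z\|^2\les\delta/\kappa$. In Case I, also $\|\na Z\|^2\les\lambda\delta/\kappa$.
\end{proposition}
\begin{proof}
The function $f(\rho)$ is a $1$-Lipschitz function of $u$, and it is equimeasurable with $f(r)$. So $Z\in H^1(M)$, $\int Z=0$ and $-2\int Zf(r)=\|Z\|^2$.

\emph{Step 1: an energy inequality.} We have
\[
\|\na Z\|^2=\|\na f(\rho)\|^2-\|\na f(r)\|^2-2\int\na Z\cdot\na f(r).
\]
The first two terms together equal $\int\chi^2Wq(1-q)\le2\delta$. In the third, $\na f(r)=-\chi b\na r+\chi bq\na r$ and $\|\chi bq\|^2\le2\delta$. Moreover,
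\[
\dv(\chi b\na r)=\lambda_\Om\chi u^*+\chi'b=\lambda_\Om(f+h(0))+k,
\]
where $k=\lambda_\Om(\chi u^*-f-h(0))+\chi'b$. Integrating by parts, we obtain
\begin{equation}\label{energy}
\|\na Z\|^2\le\lambda_\Om\|Z\|^2+2\delta+C\sqrt\delta\,\|\na Z\|+2\Big|\int Zk(r)\Big|.
\end{equation}

The function $k$ vanishes on $[0,s_1]$ and is constant beyond $s_1+\tau$. With $b_1=b(s_1)$, Lemma~\ref{l:W}(a) gives $|k|\les b_1/\ell$ and $|k'|\les b_1/\ell^2$. Put
\[
\I=\ell^{-2}\int_{s_1-\tau}^{s_1+\tau}Wg,\qquad Y=E_{s_1-\tau}\setminus B_{s_1},\qquad\hat Z=\one_Y\big(f(\rho)-f(s_1-\tau)\big).
\]
Then $0\le\hat Z\le|Z|$. For $s\in[s_1-\tau,s_1-\tau/2]$ we have $Y\subset E_s\setminus B_{s+\tau/2}$, so $|Y|\le2S(s)g(s)/\tau$. Averaging in $s$ gives $b_1^2|Y|\les\I$.

Now write $Z=\int|f'(s)|(\one_{E_s}-\one_{B_s})\,ds$. For $|s-s_1|\le\tau$ we may replace $k(r)$ by $k(r)-k(s)$, which is bounded by $Cb_1\ell^{-2}\min(|r-s|,\tau)$. These levels contribute $O(\I)$ to $\int Zk$. The levels $s<s_1-\tau$ contribute $\int\hat Zk$. Hence
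\begin{equation}\label{Zk}
\Big|\int Zk(r)\Big|\les\I+\I^{1/2}\,\ell^{-1}\|\hat Z\|.
\end{equation}

\emph{Step 2: Case I.} The set $\{Z\ne0\}$ has volume at most $2m(s_1+\tau)$. By \eqref{coerc} and the Faber-Krahn inequality, $\|\na Z\|^2\ge4\lambda\|Z\|^2\ge2\lambda_\Om\|Z\|^2$. In particular $\ell^{-1}\|\hat Z\|\les\|\na Z\|$. Now \eqref{energy}, \eqref{Zk} and Proposition~\ref{p:prop} give
\[
\lambda\|Z\|^2\les\|\na Z\|^2\les\delta+\I\les\lambda\delta/\kappa.
\]

\emph{Step 3: Case II.} Here $\I\les\delta$, because $W\les\K\ell$ and $g\les\delta/\K$ on $[s_0,s_0+2\tau]$. The Poincar\'e inequality gives $\|\na Z\|^2\ge n\|Z\|^2\ge2\lambda_\Om\|Z\|^2$. Suppose we know that
\begin{equation}\label{hardy}
\ell^{-1}\|\hat Z\|\les\|\na Z\|+\sqrt\delta.
\end{equation}
Then \eqref{energy} and \eqref{Zk} give $n\|Z\|^2\le\|\na Z\|^2\les\delta$, as required.

Let $n\ge3$. Since $\dv(H\na r)=H^2-V$ and $V=n-1+H^2/(n-1)$,
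\[
\tfrac12\|HZ\|^2\le(n-1)\|Z\|^2+2\|HZ\|\|\na Z\|.
\]
With the Poincar\'e inequality, this gives $\|Z/\ell(r)\|\les\|\na Z\|$. As $\ell(r)\les\ell$ for $r>s_1$, \eqref{hardy} follows.

Let $n=2$. Then $\{r>s_1\}$ is a disc of radius $\asymp\ell$, and $S(s_1)\asymp\ell$. If $Y$ fills at most half of this disc, the Poincar\'e inequality on the disc gives $\ell^{-1}\|\hat Z\|\les\|\na Z\|+b_1|Y|^{1/2}$, which implies \eqref{hardy}. Otherwise $F(s_1)^2\les b_1^2|Y|\les\delta$. In that event $|f'(s)|\les\sqrt\delta/\sin s$, and directly $\|Z\|\le2\|f(r)-f(\pi/2)\|\les\sqrt\delta$.
\end{proof}

For the lower part, define
\[
\Theta(x)=\int_Jb(s)^2\min(|r(x)-s|,\tau)\,\one_{E_s\Delta B_s}(x)\,ds,\qquad\text{so that}\qquad\int_M\Theta=\int_JWg\les\frac\delta\kappa.
\]

\begin{lemma}\label{l:bottom}
We have $|h(\rho)-h(r)|^2\les\Theta$ pointwise.
\end{lemma}
\begin{proof}
We first check that
\begin{equation}\label{minh}
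\min\big(h(s),h(0)-h(s)\big)\les\ell\,b(s)\qquad\text{for }s_1\le s\le R.
\end{equation}
In Case I, $h\le u^*\les b/(\lambda\ell)\les\ell b$. In Case II, use $|H|\ge1/\ell(r)-\sqrt V$ and $\int_J\sqrt V\le1$. They give $S(s)/S(t)\les e^{-c(s-t)/\ell}$ for $s_0\le t\le s$. So $h(0)-h(s)\le F(s)\int_{s_0}^sS^{-1}\les\ell b(s)$.

Fix a point with $\omega=|h(\rho)-h(r)|>0$. Consider the levels $s$ for which $h(s)$ lies in the open middle third between $h(\rho)$ and $h(r)$. They belong to $(s_1,R)$, and the point lies in $E_s\Delta B_s$. By \eqref{minh}, $\omega\les\ell b(s)$. If $|r-s|\le\tau$, then also $\omega\le3|h(r)-h(s)|\les b(s)|r-s|$. The integral of $|h'|\le b$ over these levels equals $\omega/3$. Hence $\omega^2=3\int|h'(s)|\,\omega\,ds\les\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We have $u-u^*=Z+h(\rho)-h(r)$. So \eqref{main} follows from \eqref{radial}, Propositions~\ref{p:prop} and \ref{p:top}, and Lemma~\ref{l:bottom}.

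For the last claim, let $\Om$ be a union of two disjoint balls of volume $v/2$, so that $\delta=\kappa$. On $\R^n$ and $H^n$, place them far apart. Then $|\Om\Delta B|\ge v$ for every ball $B$ of volume $v$.

On $S^n$, place them at antipodal points, and let $u_1,u_2$ be their eigenfunctions. Both $u_1$ and $(u_1+u_2)/\sqrt2$ are admissible choices of $u_\Om$. Suppose each is within distance $\alpha$ of the eigenfunction of some ball of volume $v$. The second is invariant under the antipodal map, so that map moves every such $u_B$ by at most $2\alpha$. Then $\sqrt2=\|u_1-u_2\|\le4\alpha$, that is, $\alpha^2\ge1/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:grad}]
We are in Case I. Let $\tilde b=(1-\chi)b$ and $\hat r=\min(r,R)$, and set
\[
e_1=\one_\Om\big(\na h(\rho)+\tilde b(\rho)\na r\big),\qquad e_2=\one_B\big(\na h(r)+\tilde b(r)\na r\big),\qquad e_3=\tilde b(\hat r)-\tilde b(\rho).
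\]
Then
\begin{equation}\label{grad}
\na u-\na u^*=\na Z+e_1-e_2+e_3\na r+b(R)(\one_B-\one_\Om)\na r.
\end{equation}
We show that $\|e_i\|^2\les\lambda\delta/\kappa$ for each $i$. First, $\|e_2\|^2\le\int Wq\le2\delta$.

On $\pa^*E_s$ we have $e_1=-\tilde b(s)((1-q)\gamma\nu-\na r)$. By \eqref{coarea}, \eqref{q} and Lemma~\ref{l:split}(d),
\[
\int_{\pa^*E_s}\frac{|(1-q)\gamma\nu-\na r|^2}\gamma=qS+2(1-q)\Big(S-\int_{\pa^*E_s}\nu_r\Big)\les S\Big(q+\frac g{\tau^2}\Big).
\]
The levels $s>R_1$, where $q=1$, contribute at most $\int Wq$. So $\|e_1\|^2\les\delta+\ell^{-2}\int_JWg\les\lambda\delta/\kappa$.

Next, $\tilde b$ vanishes on $[0,s_1]$ and $|\tilde b'|\les b/\ell$. If $|\rho-\hat r|\le\tau$, this gives $e_3^2\les\ell^{-2}\Theta$. If $|\rho-\hat r|>\tau$, let $t$ be either of $\rho$ and $\hat r$, and suppose $t>s_1$. The levels between $\rho$ and $\hat r$ within distance $\tau$ of $t$ lie in $J$, and they contribute $\ges\tau^2b(t)^2$ to $\Theta$. So again $e_3^2\les\ell^{-2}\Theta$. Thus $\|e_3\|^2\les\lambda\delta/\kappa$.

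The last term in \eqref{grad} vanishes on $\Om\cap B$. By Lemmas~\ref{l:split}(a), \ref{l:W} and \ref{l:K} and Proposition~\ref{p:prop}, its squared norm is
\[
b(R)^2|\Om\Delta B|\les W(R)\sqrt{g(R)}\les W(R)\,\ell\,\sqrt{\delta/\kappa}\les\lambda\sqrt{\delta/\kappa}.
\]
Together with Proposition~\ref{p:top} and \eqref{radial}, this gives
\[
\int_{\Om\cap B}|\na u-\na u_B|^2\les\lambda\,\frac\delta\kappa,\qquad\int_M|\na u-\na u_B|^2\les\lambda\sqrt{\frac\delta\kappa},
\]
which completes the proof.
\end{proof}

\end{document}
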